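\documentclass[12pt]{amsart}
\usepackage{fullpage,amsthm,amsmath,amssymb,esint,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Op}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{The Free Boundary in Signorini's Problem of Linear Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an isotropic elastic body in contact with a rigid, frictionless support. For real analytic data we show that the boundary of the contact set is countably $(n-2)$-rectifiable, and locally finite in the plane. The contact surface may be curved and the material inhomogeneous. The main obstacle is that the gap and the pressure could, {\it a priori}, vanish together to infinite order. We exclude this using the sign of the gap, and then describe the contact by means of almost monotone quantities.
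\end{abstract}

\tableofcontents

\section{Introduction}

We study the following free boundary problem. An elastic body occupies an open set $\Omega\subset\R^n$, $n\ge2$, and a part $\Gamma$ of its boundary faces a rigid, frictionless support. Let $\nu$ be the inner unit normal and $\sigma(u)=\lambda(\dv u)I+\mu(\nabla u+\nabla u^T)$ the stress. The displacement $u$ solves
\begin{equation}\label{sig}
\begin{aligned}
&-\dv\sigma(u)=f\ \text{ in }\Omega,\qquad \sigma(u)\nu=-p\,\nu\ \text{ on }\Gamma,\\
&g:=u\cdot\nu+\varphi\ge0,\qquad p\ge0,\qquad gp=0\ \text{ on }\Gamma .
\end{aligned}
\end{equation}
Here $\varphi$ is the initial distance to the support, $g$ is the {\bf gap} and $p$ is the {\bf pressure}. The contact set $\{g=0\}$ is not prescribed, and its boundary in $\Gamma$ is the {\bf free boundary}. Our question is how large the free boundary can be.

The problem was posed by Signorini \cite{Sig}, and Fichera \cite{Fic} proved the existence of weak solutions. Kinderlehrer \cite{Kin} studied their regularity and, under additional hypotheses, the contact set of a planar body. Schumann \cite{Sch} obtained $C^{1,\alpha}$ regularity by reducing \eqref{sig} to a scalar inequality on the boundary. For flat $\Gamma$ and constant $\lambda,\mu$ much more is known. Andersson \cite{And} proved optimal regularity, and regularity of the free boundary near the points of least order. R\"uland and Shi \cite{RS2} reduced this case to the obstacle problem for the half Laplacian, where the results of Focardi and Spadaro \cite{FS} on the whole free boundary are available. That reduction is lost when $\Gamma$ is curved or the moduli vary. To our knowledge it was not known in that generality, for $n\ge3$, whether the free boundary has zero surface measure.

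We prove the following (see Definition \ref{data} for the hypotheses).

\begin{thm}\label{main}
Let $u$ be a weak solution of \eqref{sig} with analytic data, and let $\Gamma$ be connected. Then $g$ and $p$ are continuous. Unless both vanish identically, the set $Z:=\{g=p=0\}$ has the following structure.
\begin{itemize}
\item If $n=2$, it is locally finite in $\Gamma$.
\item If $n\ge3$, it is covered by countably many compact $(n-2)$-rectifiable sets of finite $\mathcal H^{n-2}$ measure.
\end{itemize}
In all cases the free boundary has Hausdorff dimension at most $n-2$.
\end{thm}

The last assertion holds because the free boundary lies in $Z$, and is empty if $g\equiv0$. The dimension cannot be lowered, since a set that separates $\Gamma$ has dimension at least $n-2$. Analyticity cannot be replaced by smoothness. Indeed, if $f=0$ and $\varphi\geq 0$, then $u=0$ is a solution whose contact set is $\{\varphi=0\}$, and for $\varphi\in C^\infty$ this is an arbitrary closed set. For $n\geq3$ we do not prove that $\mathcal H^{n-2}(Z)$ is locally finite.

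Theorem \ref{main} rests on a description of every point of $Z$. Put $\varkappa:=2\mu(\lambda+\mu)/(\lambda+2\mu)$.

\begin{thm}\label{main2}
In the setting of Theorem \ref{main}, suppose that $(g,p)\not\equiv(0,0)$. Let $x_0\in Z$, use a chart of $\Gamma$ which is centered at $x_0$ and isometric there, and set $m(r):=\sup_{B_r}(g+rp)$.
\begin{itemize}
\item The limit $\gamma=\lim_{r\downarrow0}\log m(r)/\log r$ exists and lies in $[3/2,\infty)$.
\item Every sequence $r\downarrow0$ has a subsequence along which $m(r)^{-1}\big(g(rx),\,rp(rx)/\varkappa(x_0)\big)$ converges locally uniformly to $(w_0,-\partial_nw_0)|_{x_n=0}$. Here $w_0$ is a nonzero $\gamma$-homogeneous solution of the scalar thin obstacle problem.
\item If $\gamma$ is an even integer, then $g(x)=q(x)+o(|x|^\gamma)$ for a nonzero homogeneous polynomial $q$ of degree $\gamma$.
\end{itemize}
\end{thm}

The scalar analogue of \eqref{sig} is well understood; see Lewy \cite{Lew} for the plane and \cite{ACS,GP,FS} for higher dimensions. Variable coefficients and quasilinear equations are treated in \cite{KRS,FSV}. In these works a frequency function or a Carleman estimate is applied to the solution itself. This does not help for \eqref{sig}, because $u$ need not be small near $Z$. By the Cauchy--Kovalevskaya theorem there are local solutions with $g=p=0$ and any analytic tangential displacement. When $\Gamma$ is curved, the tangential displacement is coupled to $g$ and $p$ in a nonlocal way.

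We get around this with the idea that Engelstein \cite{Eng} used for the two-phase problem for harmonic measure. He attaches to each boundary point a scalar function which is harmonic up to a defect, and the defect is smaller by a power of $r$ than the natural size of the function. The quantities of Almgren and Monneau are then almost monotone, provided one has a lower bound that loses less than this power. Non-degeneracy and uniqueness of blowups follow. In \cite{Eng} the preliminary lower bound comes from Reifenberg flatness. Here we need another source for it.

The paper runs as follows. Section \ref{sec:reg} reduces \eqref{sig} to the boundary, in the manner of Schumann. In Section \ref{sec:fin} we show that $g$ and $p$ vanish to finite order. The idea that a sign condition can yield such a result is due to Baouendi and Rothschild \cite{BR}, who treated harmonic functions. Berhanu \cite{Ber} extended their theorem to scalar analytic operators. Our proof uses spherical means with complex radius. It requires a continuation of the boundary kernel to a large complex cone, which we obtain in the appendix by the complex deformations of scattering theory \cite{AC,Hun}. Section \ref{sec:blow} carries out the scheme of \cite{Eng} and proves Theorem \ref{main2}. Section \ref{sec:rect} proves Theorem \ref{main} by the method of Naber and Valtorta \cite{NV}, which was first applied to thin obstacles in \cite{FS}.

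\section{Notation and Definitions}

We set $d:=n-1$ and fix $\alpha:=1/4$. Balls $B_r$ lie in $\R^d$, which we identify with $\{x_n=0\}$. We write $B_r^+$ and $S_r^+$ for the upper half ball and half sphere in $\R^n$.

\begin{defin}\label{data}
The data are {\bf analytic} if $\Gamma$ is a relatively open part of $\partial\Omega$ and a real analytic hypersurface with $\Omega$ on one side, $\varphi$ is analytic on $\Gamma$, and $\lambda,\mu,f$ are analytic near $\Gamma$, with $\mu>0$ and $n\lambda+2\mu>0$.

A {\bf weak solution} is a field $u$ of class $H^1$ near each point of $\Gamma$ for which there is $p\in H^{-1/2}_{\rm loc}(\Gamma)$ with
\[
\int_\Omega\sigma(u):\nabla\phi-f\cdot\phi=\langle p,\phi\cdot\nu\rangle
\]
for all smooth $\phi$ supported near a point of $\Gamma$, and such that $g\ge0$, $p\ge0$ and $\langle p,\zeta g\rangle=0$ for all $\zeta\in C_c^\infty(\Gamma)$.
\end{defin}

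A solution of the {\bf thin obstacle problem} is a function $w_0\in C^1(\overline{\R^n_+})$ which is harmonic in $\R^n_+$ and satisfies $\min\{w_0,-\partial_nw_0\}=0$ on $\{x_n=0\}$. We use two facts from the scalar theory.

\begin{thm}[\cite{RS1}]\label{schauder}
Let $\Op$ be a smooth domain and $B$ a unit ball centered on $\partial\Op$. Let $w\in H^1(\Op\cap B)$ be harmonic and satisfy $\min\{w,-\partial_\nu w-F\}=0$ weakly on $\partial\Op\cap B$, where $F\in C^\alpha$. Then
\[
\|w\|_{C^{1,\alpha}(\overline\Op\cap\frac12B)}\le C\big(\|w\|_{L^2(\Op\cap B)}+\|F\|_{C^\alpha}\big).
\]
\end{thm}

To pass to the form in \cite{RS1}, subtract a solution of the Neumann problem, flatten the boundary by normal coordinates and reflect evenly. The result is a thin obstacle problem with Lipschitz coefficients and a $C^{1,\alpha}$ obstacle.

\begin{thm}[\cite{ACS}; \cite{GP}, Section 1.3]\label{hom}
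Let $w_0\ne0$ be a $\gamma$-homogeneous solution of the thin obstacle problem with $\gamma>1$. Then $\gamma\ge3/2$. If $\gamma$ is an even integer, then $w_0$ is a harmonic polynomial, even in $x_n$.
\end{thm}

Finally, for $j\in\{0,1\}$ we write $\phi=O_j(r^\beta)$ if $\|\phi(r\,\cdot)\|_{C^{j,\alpha}(B_1)}\le Cr^\beta$ for all small $r$.

\section{$g$ is $C^{1,\alpha}$}\label{sec:reg}

Fix a point of $\Gamma$. Choose a bounded smooth domain $\Op\subset\Omega$ which agrees with $\Omega$ near this point and on whose closure $\lambda,\mu,f$ are as in Definition \ref{data}. Fix a nonzero $V\in C_c^\infty(\Op)$ with $V\ge0$. For $\phi\in H^{1/2}(\partial\Op)$, let $\mathcal P\phi$ minimize
\[
\int_\Op\sigma(v):\nabla v+V|v|^2\qquad\text{among all }v\in H^1(\Op;\R^n)\text{ with }v\cdot\nu=\phi .
\]
The form is coercive by Korn's inequality. So $v=\mathcal P\phi$ is the unique solution of an elliptic boundary value problem, and its traction is normal. Define $T\phi$ by $\sigma(v)\nu=-(T\phi)\nu$.

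By the calculus of elliptic boundary problems \cite{BdM}, $\mathcal P$ is a Poisson operator and $T$ is a classical pseudodifferential operator of order one. The principal symbol of $T$ is found by freezing coefficients on a half space. For $\phi=e^{i\xi\cdot x'}$ and $\theta=(\lambda+\mu)/(\lambda+2\mu)$, the decaying solution there is
\[
v_n=(1+\theta|\xi|x_n)e^{-|\xi|x_n}\phi,\qquad v'=\frac{i\xi}{|\xi|}(1-\theta-\theta|\xi|x_n)e^{-|\xi|x_n}\phi,
\]
and $-\sigma_{nn}=\varkappa|\xi|\phi$ at $x_n=0$. Hence $T$ has principal symbol $\varkappa(x)|\xi|_{h(x)}$, where $h$ is the metric of $\partial\Op$.

Let $\mathcal U\subset\Gamma$ be a small neighborhood of our point. We identify it with a ball in $\R^d$ by an analytic chart with $h(0)=I$. Let $K(x,y)$ be the kernel of $T$ with respect to Lebesgue measure in the chart. The form of the symbol gives a constant $c_*>0$ such that
\begin{equation}\label{realK}
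|x-y|^{d+1}K(x,y)\to-c_*\qquad\text{as }x,y\to0,\ x\ne y.
\end{equation}
The Poisson kernel $P_y:=\mathcal P\delta_y$ satisfies the usual bounds
\begin{equation}\label{poisson}
|P_y(x)|+|x-y|\,|\nabla P_y(x)|\le C|x-y|^{-d},
\end{equation}
and its pressure away from $y$ is $K(\cdot,y)$.

\begin{lem}\label{analytic}
If $\chi\in C_c^\infty(\mathcal U)$, then $p-T(\chi g)$ is analytic in the interior of $\{\chi=1\}$. Also, $p$ is analytic on every open set where $g=0$.
\end{lem}

\begin{proof}
Near the interior of $\{\chi=1\}$, the field $u-\mathcal P(\chi g)$ solves the Lam\'e system with force $f$, normal displacement $-\varphi$ and no tangential traction. Where $g=0$, the same is true of $u$. Solutions of analytic elliptic boundary problems are analytic up to the boundary (\cite{Mor}, Chapter 6).
\end{proof}

\begin{prop}\label{reg}
We have $g\in C^{1,\alpha}_{\rm loc}(\Gamma)$ and $p\in C^\alpha_{\rm loc}(\Gamma)$.
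\end{prop}

\begin{proof}
Let $\chi\ge0$ and $\tilde\chi$ be cutoffs in $\mathcal U$, with $\tilde\chi=1$ near the support of $\chi$. Let $\Lambda$ be the Dirichlet-to-Neumann map of the Laplacian in $\Op$. Its principal symbol is $|\xi|_h$. By Lemma \ref{analytic}, the functions $G=\chi g$ and $\Pi=\chi p/\varkappa$ satisfy
\[
\Pi=\Lambda G-F,\qquad G\ge0,\qquad\Pi\ge0,\qquad\langle\Pi,G\rangle=0,
\]
where $F$ is a smooth function plus an operator of order zero applied to $\tilde\chi g$.

We first derive the Lewy--Stampacchia bound $0\le\Pi\le|F|$. Let $v\ge0$ be the harmonic extension of $G$, let $\zeta\ge0$ be smooth on $\overline\Op$, and put $\zeta_\eps=(\zeta-v/\eps)^+$. Since $0\le\zeta-\zeta_\eps\le v/\eps$,
\[
\langle\Pi,\zeta\rangle=\langle\Pi,\zeta_\eps\rangle=\int_\Op\nabla v\cdot\nabla\zeta_\eps-\int_{\partial\Op}F\zeta_\eps\le\int_{\{v<\eps\zeta\}}|\nabla v||\nabla\zeta|+\int_{\partial\Op}|F|\zeta .
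\]
The first term on the right tends to zero with $\eps$, and the bound follows.

Thus if $g\in L^q_{\rm loc}$ with $2\le q<\infty$, then $\Lambda G\in L^q$, and so $g\in W^{1,q}_{\rm loc}$. By the Sobolev embedding and iteration, this holds for every finite $q$. Hence $F\in C^\alpha$, and Theorem \ref{schauder} applies to $v$.
\end{proof}

\begin{defin}
The {\bf order} of a point $x_0\in Z$, in a chart centered at $x_0$, is
\[
\gamma(x_0):=\sup\{\beta:\ g=O_1(r^\beta)\text{ and }p=O_0(r^{\beta-1})\}.
\]
\end{defin}

Since $g\ge0$, we have $\nabla g=0$ on $Z$. Proposition \ref{reg} therefore gives $\gamma(x_0)\ge1+\alpha$.

\section{Finite Order of Contact}\label{sec:fin}

The goal of this section is the following unique continuation theorem.

\begin{thm}\label{finite}
If $\Gamma$ is connected and $\gamma(x_0)=\infty$ for some $x_0\in Z$, then $g\equiv p\equiv0$.
\end{thm}

We will show that all the even Taylor coefficients of the spherical means of $K(\cdot,y)$ are negative, on a fixed neighborhood. For this we need \eqref{realK} at complex points. The next proposition is proved in Appendix \ref{app}.

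\begin{prop}\label{kernel}
Given $L,\eps>0$, there is $r_0>0$ with the following property. Let $|y|<r_0$ and let $\xi,\eta\in\R^d$ be orthonormal. Then the function of real $a,b$
\[
\mathcal K(a,b):=e^{(d+1)a}K\big(y+e^a(\xi\cos b+\eta\sin b),\,y\big)
\]
extends holomorphically to $\{\operatorname{Re}a<\log r_0,\ |\operatorname{Im}a|<L,\ |b|<L\}$, and $|\mathcal K+c_*|\le\eps$ there. The extension is continuous in $y,\xi,\eta$. When $d=1$, omit $\eta$ and set $b=0$.
\end{prop}

\subsection{Spherical Means} For $x_0\ne y$, $R=|y-x_0|$ and $-R<t<R$, let
\[
M_{x_0,y}(t):=\fint_{S^{d-1}}K(x_0+t\omega,y)\,d\omega .
\]

\begin{lem}\label{means}
There are $\rho_0,c,C>0$ such that, for $x_0,y\in B_{4\rho_0}$, the function $M_{x_0,y}$ extends to an even holomorphic function $\sum_jM_j(x_0,y)t^{2j}$ on $|t|<R$, and
\[
c(j+1)R^{-d-1-2j}\le-M_j(x_0,y)\le C(j+1)R^{-d-1-2j}\qquad\text{for all }j\ge0 .
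\]
\end{lem}

\begin{proof}
Let $M^0$ be the corresponding mean of $-c_*|x-y|^{-d-1}$. Pizzetti's formula and the identity $\Delta|x|^{-s}=s(s+2-d)|x|^{-s-2}$ give its coefficients:
\begin{equation}\label{flat}
M_j^0=-c_*\frac{(\frac{d+1}2)_j\,(\frac32)_j}{(\frac d2)_j\ j!}\,R^{-d-1-2j},
\end{equation}
where $(s)_j=s(s+1)\cdots(s+j-1)$. By Stirling's formula the fraction is comparable to $j+1$.

Write $M=M_{x_0,y}$. We claim that, for any $\eps>0$ and small enough $\rho_0$, $M$ is holomorphic in the disc and
\begin{equation}\label{Mbound}
|M(R\tau)-M^0(R\tau)|\le C\eps R^{-d-1}\big(|1-\tau|^{-2}+|1+\tau|^{-2}\big),\qquad|\tau|<1,
\end{equation}
with $C=C(d)$. Granting this, Cauchy's formula on $|\tau|=1-\frac1{2j+2}$ gives
\[
|M_j-M_j^0|\le C\eps(j+1)R^{-d-1-2j}.
\]
Together with \eqref{flat}, this proves the lemma once $\eps$ is small.

If $d=1$, then \eqref{Mbound} is Proposition \ref{kernel} with $e^a=R\pm t$. Let $d\ge2$ and $\xi=(x_0-y)/R$. Write $\omega=-\xi\cos\vartheta+\eta\sin\vartheta$, where $\eta\perp\xi$ is a unit vector and $0\le\vartheta\le\pi$. Then
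\[
x_0+t\omega-y=e^a(\xi\cos b+\eta\sin b),\qquad a\pm ib=\log z_\pm,\qquad z_\pm:=R-te^{\mp i\vartheta},
\]
with principal logarithms. Consequently, for small real $t$,
\begin{equation}\label{Mint}
M(t)=c_d\int\!\!\int_0^\pi e^{-(d+1)a}\,\mathcal K(a,b)\sin^{d-2}\vartheta\,d\vartheta\,d\eta .
\end{equation}
The same formula with $-c_*$ in place of $\mathcal K$ gives $M^0$. For $|t|<R/4$ the right side is holomorphic in $t$, and we may move the path of integration to
\[
\vartheta=s-\tfrac i2\sin s,\qquad0\le s\le\pi .
\]

Now let $t=R\tau$, where $\tau=|\tau|e^{i\phi}$, $|\tau|<1$ and $0\le\phi\le\pi/2$. On the new path,
\[
z_-/R=1-|\tau|e^{\frac12\sin s}e^{i(\phi+s)},\qquad z_+/R=1-|\tau|e^{-\frac12\sin s}e^{i(\phi-s)} .
\]
Neither number lies in $(-\infty,0]$. For $z_+$ this is clear. For $z_-$ it holds because $0\le\phi+s\le3\pi/2$, with equality on the left only if $s=\phi=0$.

For $0\le\varrho\le2$ and $|\psi|\le3\pi/2$ we have $|1-\varrho e^{i\psi}|\simeq|1-\varrho|+|\psi|$. Therefore
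\begin{gather*}
|z_-|/R\simeq(1-|\tau|)+\phi+s,\\
|z_+|/R\simeq(1-|\tau|)+\sin s+|\phi-s|\simeq(1-|\tau|)+\phi+s,
\end{gather*}
with absolute constants. So $|e^a|\simeq R(|1-\tau|+s)$, while $|\operatorname{Im}a|$ and $|b|$ are bounded by an absolute constant. Choose $L$ larger than this constant, and $\rho_0$ small compared with the $r_0$ of Proposition \ref{kernel}. The deformed integral \eqref{Mint} then continues $M$ to a neighborhood of every such $t$, and
\[
|M-M^0|(R\tau)\le C\eps R^{-d-1}\int_0^\pi\frac{s^{d-2}\,ds}{(|1-\tau|+s)^{d+1}}\le C\eps R^{-d-1}|1-\tau|^{-2}.
\]
Finally, $M$ and $M^0$ are even and real on the real axis. Reflection in the two axes extends $M$ to the disc and gives \eqref{Mbound}.
\end{proof}

\subsection{The Moments of the Gap}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\chi\in C_c^\infty(B_{4\rho_0})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{3\rho_0}$. By Lemma \ref{analytic}, there is $\rho\in(0,\rho_0)$ such that $\psi:=p-T(\chi g)$ is holomorphic and bounded on the complex $\rho$-neighborhood of $B_{\rho_0}$. We show that if $x_0\in B_{\rho_0}$ has infinite order, then $g=p=0$ on $B_\rho(x_0)$. Since $\rho$ does not depend on $x_0$, the set of points of infinite order is then open and closed in $\Gamma$, which proves the theorem.

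The spherical mean $\bar\psi(t)=\sum\psi_jt^{2j}$ of $\psi$ about $x_0$ satisfies $|\psi_j|\le C\rho^{-2j}$. Let $\chi_\delta$ be a standard cutoff, equal to $1$ on $B_{2\delta}(x_0)$ and supported in $B_{4\delta}(x_0)$. For small $\delta$ put
\[
F_\delta(t):=\bar\psi(t)+\int M_{x_0,y}(t)\,(1-\chi_\delta)\chi g(y)\,dy .
\]
By Lemma \ref{means}, $F_\delta$ is holomorphic on $|t|<\delta$ and bounded there by $C\delta^{-d-1}$. For real $t$ it is the spherical mean of $p-T(\chi_\delta g)$. As $x_0$ has infinite order and $T:C^{1,\alpha}\to C^\alpha$ is bounded, this mean is $O(\delta^k)$ for every $k$.

By the two-constants theorem, $F_\delta=O(\delta^k)$ on the disc $|t|\le\delta/2$ for every $k$. So each Taylor coefficient of $F_\delta$ tends to zero with $\delta$. Since $g\ge0$, Lemma \ref{means} and Fatou's lemma yield
\[
c(j+1)\int\chi g(y)\,|y-x_0|^{-d-1-2j}\,dy\le|\psi_j|\le C\rho^{-2j}\qquad\text{for all }j .
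\]
Letting $j\to\infty$, we find that $g=0$ on $B_\rho(x_0)$. By Lemma \ref{analytic}, $p$ is analytic on that ball. It vanishes to infinite order at the center, so it is zero.
\end{proof}

From now on $(g,p)\not\equiv(0,0)$, so every point of $Z$ has finite order.

\section{Blowups and Non-degeneracy}\label{sec:blow}

Fix $x_0\in Z$ and a chart centered at $x_0$ and isometric there. Divide $p$ and $T$ by $\varkappa(x_0)$. Write $\gamma=\gamma(x_0)$ and fix a non-integer $\beta\in(\gamma-\frac18,\gamma)$. Then $\beta>1$ and $g=O_1(r^\beta)$. Constants in this section may depend on $x_0$.

\subsection{A Scalar Function with Small Defect} The following lemma is of a type that goes back to Calder\'on and Zygmund \cite{CZ}.

\begin{lem}\label{taylor}
Let $A$ be a pseudodifferential operator of order $j\in\{0,1\}$. Let $\phi\in C_c^{j,\alpha}(\R^d)$ satisfy $\phi=O_j(r^\beta)$. Then $A\phi=P+O_0(r^{\beta-j})$ for some polynomial $P$.
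\end{lem}

\begin{proof}
Write $\phi=\sum_{i\ge0}\phi_i$ with a dyadic partition of unity, so that $\phi_i$ lives where $|x|\simeq2^{-i}$. The kernel bounds for $A$ give
\[
|\nabla^\ell A\phi_i|\le C_\ell2^{-i(\beta-j-\ell)}\qquad\text{on }B_{c2^{-i}}.
\]
Let $P_i$ be the Taylor polynomial of $A\phi_i$ at $0$ of degree $\lfloor\beta-j\rfloor$. Then $P=\sum P_i$ converges.

Given $r$, let $i_0$ be the last index with $c2^{-i_0}\ge r$. By Taylor's formula, and since $\beta$ is not an integer, both $\sum_{i\le i_0}(A\phi_i-P_i)$ and $\sum_{i>i_0}P_i$ are at most $Cr^{\beta-j}$ in the rescaled $C^1(B_r)$ norm.

It remains to bound $A\sum_{i>i_0}\phi_i$. If $\mathsf a$ is the symbol of $A$, the rescaled symbols $r^j\mathsf a(rx,\xi/r)$ are bounded in $S^j$ for $|\xi|\ge1$. For $|\xi|\le1$ they are bounded together with their $x$-derivatives. The corresponding operators thus map $C^{j,\alpha}$ functions supported in a fixed ball to $C^\alpha(B_1)$, uniformly in $r$. This gives the bound $Cr^{\beta-j}$ for the last term.
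\end{proof}

\begin{lem}\label{almost}
There is a harmonic function $w$ on $\R^n_+$, of class $C^{1,\alpha}$ up to the boundary, such that near the origin of $\{x_n=0\}$
\[
w=g,\qquad-\partial_nw=p+E,\qquad E=O_0(r^\beta).
\]
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ near $0$. The principal symbol of $T$ at the origin is $|\xi|$. So, near $0$ and up to a smoothing operator,
\[
T=(-\Delta)^{1/2}+\sum_ix_iA_i+A_0,
\]
where $A_1,\dots,A_d$ have order one and $A_0$ has order zero. By Lemmas \ref{analytic} and \ref{taylor},
\[
p=(-\Delta)^{1/2}(\chi g)+P-E
\]
with $P$ a polynomial and $E=O_0(r^\beta)$. Take for $w$ the Poisson extension of $\chi g$ minus the harmonic polynomial $\sum_i(-1)^ix_n^{2i+1}\Delta^iP/(2i+1)!$.
\end{proof}

The expected size of $p$ is $r^{\gamma-1}$, so $E$ is smaller by almost a full power of $r$. Theorem \ref{schauder} gives
\begin{equation}\label{sch}
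\|w(r\,\cdot)\|_{C^{1,\alpha}(B^+_{1/2})}+r\|p(r\,\cdot)\|_{C^\alpha(B_{1/2})}\le C\big(\|w(r\,\cdot)\|_{L^2(B_1^+)}+r^{\beta+1}\big).
\end{equation}

\subsection{Almost Monotonicity of the Frequency} Define
\begin{gather*}
H(r)=r^{1-n}\int_{S_r^+}w^2,\qquad D(r)=r^{2-n}\int_{B_r^+}|\nabla w|^2,\\
I(r)=r^{1-n}\int_{S_r^+}w\,x\cdot\nabla w,\qquad J(r)=r^{1-n}\int_{S_r^+}(x\cdot\nabla w)^2 .
\end{gather*}
Note that $pg=0$ and $p\nabla g=0$. Integration by parts and Rellich's identity give
\begin{equation}\label{ids}
\begin{aligned}
rH'&=2I,\\
D&=I+r^{2-n}\int_{B_r}gE=I+O(r^{2\beta+1}),\\
rD'&=2J+2r^{2-n}\int_{B_r}(x\cdot\nabla g)E=2J+O(r^{2\beta+1}).
\end{aligned}
\end{equation}
To compare these errors with $H$ we need a lower bound that loses only a small power. It plays the role of the Reifenberg flatness estimate in \cite{Eng}. We obtain it from the finiteness of $\gamma$ and a formula of Weiss type, as in \cite{GP}.

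\begin{lem}\label{lower}
For small $r$ we have $H(r)\ge r^{2\gamma+1/4}$.
\end{lem}

\begin{proof}
Let $\tau=\gamma+\frac18$ and $W=r^{-2\tau}(D-\tau H)$. Since $2\beta+1-2\tau>\frac12$, \eqref{ids} yields
\[
rW'=2r^{-2\tau}(J-2\tau I+\tau^2H)+O(r^{1/2}),\qquad r(r^{-2\tau}H)'=2W+O(r^{1/2}).
\]
The expression in parentheses is the integral of a square. So $W+Cr^{1/2}$ is nondecreasing, and $W(0+)\in[-\infty,\infty)$ exists.

Suppose $W(0+)\ge0$. Then $W\ge-Cr^{1/2}$, and $r^{-2\tau}H$ stays bounded as $r\downarrow0$. By \eqref{sch}, $g=O_1(r^\tau)$ and $p=O_0(r^{\tau-1})$, which contradicts $\tau>\gamma$. Hence $W(0+)<0$, and the second identity shows that $r^{-2\tau}H\to\infty$.
\end{proof}

Let $N=D/H$ be Almgren's frequency \cite{Alm}, and let $\Xi:=(JH-I^2)/H^2\ge0$.

\begin{prop}\label{almgren}
The limit $N(0+)$ exists and is finite. For small $r$,
\begin{equation}\label{Nprime}
rN'=2\,\Xi+O(r^{1/2}),\qquad I/H=N+O(r^{1/2}).
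\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lower}, $r^{2\beta+1}\le r^{1/2}H$. So \eqref{ids} gives the second identity, and also
\[
rN'=\frac{rD'}H-\frac{2ID}{H^2}=2\,\Xi+O\big(r^{1/2}(1+N)\big).
\]
Thus $\log(1+N)+Cr^{1/2}$ is nondecreasing. It follows that $N$ is bounded near zero and has a limit there.
\end{proof}

Define the blowups $w_r(x):=w(rx)/\sqrt{H(r)}$.

\begin{prop}\label{blowup}
Every sequence $r\downarrow0$ has a subsequence along which $w_r$ converges in $C^1_{\rm loc}(\overline{\R^n_+})$ to a nonzero $\gamma$-homogeneous solution $w_0$ of the thin obstacle problem. Along it, $rp(r\,\cdot)/\sqrt{H(r)}\to-\partial_nw_0$ locally uniformly. Moreover $N(0+)=\gamma$, and for small $r$
\begin{equation}\label{mH}
m(r)\simeq\sqrt{H(r)}\simeq\sqrt{H(2r)} .
\end{equation}
\end{prop}

\begin{proof}
Let $\gamma'=N(0+)\geq 0$. By \eqref{ids} and \eqref{Nprime}, $r(\log H)'=2N+O(r^{1/2})\to2\gamma'$. Hence $H$ is doubling, $H(s)\le CH(r)$ for $s\le r$, and $\log H(r)/\log r\to2\gamma'$. By Lemma \ref{lower}, for each fixed $R$,
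\begin{equation}\label{Er}
\big\|rE(r\,\cdot)/\sqrt{H(r)}\big\|_{C^\alpha(B_R)}\le C_Rr^{3/4}.
\end{equation}
So \eqref{sch} bounds $w_r$ in $C^{1,\alpha}(B_R^+)$. A subsequence converges to a solution $w_0$ of the thin obstacle problem with $\int_{S_1^+}w_0^2=1$. Its frequency is identically $\gamma'$. The identities \eqref{ids} hold for $w_0$ without error, so its $\Xi$ vanishes, and $w_0$ is $\gamma'$-homogeneous.

The Cauchy data of $w_0$ cannot both vanish on an open subset of $\{x_n=0\}$. By compactness, both $m(r)$ and $\|g(r\,\cdot)\|_{C^{1,\alpha}(B_1)}+r\|p(r\,\cdot)\|_{C^\alpha(B_1)}$ are therefore comparable to $\sqrt{H(r)}$. This gives \eqref{mH} and $\gamma'=\gamma$.
\end{proof}

Proposition \ref{blowup} and Theorem \ref{hom} prove the first two assertions of Theorem \ref{main2}.

\subsection{Monneau's Formula at Points of Even Order} The following argument is that of \cite{Mon,GP}, in the almost monotone form of \cite{Eng}.

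\begin{proof}[End of the proof of Theorem \ref{main2}]
Let $\gamma$ be an even integer, and put $\widehat H=r^{-2\gamma}H$. By \eqref{Nprime}, $N\ge\gamma-Cr^{1/2}$. So $r(\log\widehat H)'\ge-Cr^{1/2}$, and $\widehat H$ has a finite limit at zero. It follows that $r^{-2\gamma}(D-\gamma H)\ge-Cr^{1/2}$.

Let $q$ be a $\gamma$-homogeneous harmonic polynomial, even in $x_n$ and nonnegative on $\{x_n=0\}$. Set
\[
\mathcal M(r,q):=r^{1-n-2\gamma}\int_{S_r^+}(w-q)^2 .
\]
Integrating by parts shows that $D-\gamma H$ is unchanged when $w$ is replaced by $w-q$. Hence
\[
r\mathcal M'=2r^{-2\gamma}(D-\gamma H)-2r^{2-n-2\gamma}\int_{B_r}(g-q)(p+E)\ge-Cr^{1/2},
\]
because $gp=0$ and $qp\ge0$. Thus $\mathcal M(0+,q)$ exists, and $\mathcal M(r,q)\ge\mathcal M(0+,q)-Cr^{1/2}$.

Suppose that $\widehat H(0+)=0$. By Theorem \ref{hom} we may take for $q$ a limit of blowups $w_{r_j}$. Then $\mathcal M(0+,q)=\int_{S_1^+}q^2=1$, and the last inequality reads
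\[
\widehat H(r_j)-2\widehat H(r_j)^{1/2}\int_{S_1^+}w_{r_j}q\ge-Cr_j^{1/2}.
\]
Divide by $\widehat H(r_j)^{1/2}$, which is at least $r_j^{1/8}$ by Lemma \ref{lower}. In the limit we get $-2\ge0$, which is absurd. So $\widehat H(0+)>0$.

Now $r^{-\gamma}w(r\,\cdot)$ converges along some sequence to a nonzero polynomial $q$ of the above type. For this $q$ we have $\mathcal M(0+,q)=0$, so every other limit equals $q$. The trace of $q$ on $\{x_n=0\}$ is nonzero because $q$ is even and harmonic.
\end{proof}

\section{The Free Boundary is Rectifiable}\label{sec:rect}

We first prove Theorem \ref{main} for $n=2$. Suppose that points $x_j\in Z\setminus\{x_0\}$ converge to $x_0\in Z$, and blow up at the scales $|x_j-x_0|$. The Cauchy data of the limit $w_0$ both vanish at $1$ or at $-1$. By homogeneity they vanish on a half line, so $w_0=0$. This contradicts Proposition \ref{blowup}. As $Z$ is closed in $\Gamma$, it is locally finite.

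Now let $n\ge3$. We work in one chart, so small that $|h(y)^{\pm1/2}-I|\le1/10$. At $y\in Z$ we apply Section \ref{sec:blow} in the coordinates $x\mapsto y+h(y)^{-1/2}x$. Set
\[
m_y(r):=\sup_{B_r(y)}(g+rp),\qquad\delta_y(r):=r^{1/2}+\int_r^{8r}\Xi(s)\,\frac{ds}s,\qquad\mathcal A:=\{x\in\R^d:3<|x|<4\}.
\]
By \eqref{Nprime}, the sum of $\delta_y(r)$ over all small dyadic $r$ is finite.

\subsection{Approximation by Hyperplanes}

\begin{lem}\label{three}
For each $y\in Z$ there is an integer $j$ such that the following hold for all $r\le1/j$.
\begin{enumerate}
\item $0<m_y(2r)\le j\,m_y(r)$.
\item If $U=g$ or $U=rp$, there is a number $\ell$ such that, for all $z\in B_r(y)$ and $\zeta\in C_c^\infty(\mathcal A)$,
\[
\big|\big\langle(x-y)\cdot\nabla U-\ell U,\ \zeta(\tfrac{x-z}r)\big\rangle\big|\le j\,r^dm_y(r)\,\delta_y(r)^{1/2}\|\zeta\|_{C^2}.
\]
\item For one of these two choices of $U$, there is $\zeta\in C_c^\infty(\mathcal A)$ with $\|\zeta\|_{C^2}\le j$ and
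\[
\int U(y+rx)\zeta(x)\,dx=0,\qquad\Big|\int U(y+rx)\nabla\zeta(x)\,dx\Big|=m_y(r).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{mH}.

For (2), observe that
\[
s^{1-n}\int_{S_s^+}\Big(x\cdot\nabla w-\frac{I(s)}{H(s)}w\Big)^2=H(s)\,\Xi(s).
\]
By \eqref{Nprime}, $|I(s)/H(s)-N(r)|\le C\delta_y(r)$ for $r\le s\le8r$. So, for small $r$, the harmonic function $v=x\cdot\nabla w_r-N(r)w_r$ satisfies
\[
\int_{B_8^+\setminus B_1^+}v^2\le C\delta_y(r).
\]
In the sense of distributions, its Cauchy data on $\{x_n=0\}$ are
\[
(x\cdot\nabla-N(r))w_r\qquad\text{and}\qquad(x\cdot\nabla-N(r)+1)\partial_nw_r .
\]
Let $\zeta$ be supported in $\{\frac32<|x'|<6\}$, and let $\theta(x_n)$ be a cutoff which equals $1$ near $0$ and vanishes for $x_n\ge1$. Green's formula with the test functions $x_n\zeta\theta$ and $\zeta\theta$ bounds the pairing of $\zeta$ with either datum by $C\delta_y(r)^{1/2}\|\zeta\|_{C^2}$. By \eqref{Er}, the contribution of $E$ obeys the same bound. A linear change of coordinates preserves the vector field $(x-y)\cdot\nabla$, so (2) follows from \eqref{mH}.

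For (3), suppose that the claim fails along sequences $j\to\infty$ and $r_j\le 1/j$. After passing to a subsequence, for one choice of $U$ the functions $U(y+r_j\,\cdot)/m_y(r_j)$ converge locally uniformly to some $U_0\ne0$. This limit is homogeneous of a degree $\gamma_0\in\{\gamma(y),\gamma(y)-1\}$, so $\gamma_0>0$.

There is $\zeta\in C_c^\infty(\mathcal A)$ with $\int U_0\zeta=0$ and $\int U_0\nabla\zeta\ne0$. Otherwise $\nabla U_0=U_0\,e$ in $\mathcal A$ for a constant vector $e$. Euler's identity would then give $e\cdot x=\gamma_0$ on the nonempty open set $\mathcal A\cap\{U_0\ne0\}$, which is impossible. Choose also $\zeta'$ with $\int U_0\zeta'=1$. For large $j$, adding a small multiple of $\zeta'$ to $\zeta$ and normalizing gives a function as in (3) with bounded norm. This is a contradiction.
\end{proof}

Let $Z_j$ be the set of points at which Lemma \ref{three} holds with the integer $j$. Take $z\in Z_j$ and $r\le1/j$, and let $U,\zeta$ be given by (3) at $z$. Put $\widetilde U=U(z+r\,\cdot)/m_z(r)$. For $y\in Z_j\cap B_r(z)$ we have $m_y(r)\le j\,m_z(r)$. The term containing $\ell$ in (2) vanishes for this $\zeta$, so
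\[
\Big|\langle x\cdot\nabla\widetilde U,\zeta\rangle-\frac{y-z}r\cdot\langle\nabla\widetilde U,\zeta\rangle\Big|\le j^3\delta_y(r)^{1/2}.
\]
Here $\langle\nabla\widetilde U,\zeta\rangle$ is a unit vector, and neither pairing depends on $y$. Hence there is an affine hyperplane $L_{z,r}\subset\R^d$ with
\begin{equation}\label{plane}
\dist(y,L_{z,r})^2\le j^6r^2\delta_y(r)\qquad\text{for all }y\in Z_j\cap B_r(z).
\end{equation}

\subsection{Proof of the Main Theorem} Let $k=d-1=n-2$. For a measure $\mathfrak m$ on $\R^d$, write
\[
\beta_{\mathfrak m}(z,t)^2:=\inf_L\,t^{-k-2}\int_{B_t(z)}\dist(y,L)^2\,d\mathfrak m(y),
\]
where $L$ ranges over affine hyperplanes. We use two known results.

\begin{thm}[\cite{NV}, Theorem 3.4]\label{NV}
There are $\eps_d,C_d>0$ with the following property. Let $B_{r_i}(x_i)\subset B_2$ be disjoint balls and $\mathfrak m=\sum r_i^k\delta_{x_i}$. If
\[
\int_{B_s(x)}\int_0^s\beta_{\mathfrak m}(z,t)^2\,\frac{dt}t\,d\mathfrak m(z)\le\eps_ds^k
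\]
for all $B_s(x)\subset B_2$, then $\mathfrak m(B_1)\le C_d$.
\end{thm}

\begin{thm}[\cite{AT}]\label{AT}
Let $S$ be compact, with $\mathcal H^k(S)<\infty$, and let $\mathfrak m=\mathcal H^k|_S$. If $\int_0^1\beta_{\mathfrak m}(z,t)^2\,dt/t<\infty$ for $\mathfrak m$-almost every $z$, then $S$ is $k$-rectifiable.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} for $n\ge3$]
Let $\eta>0$ be a small dimensional constant, chosen below. Within our chart, $Z$ is the countable union of the sets
\[
S=\Big\{y\in Z_j:\ j^6\sum_{r\le r_1}\delta_y(r)\le\eta\Big\},
\]
where $j\in\mathbb N$, $r_1\le1/j$ is dyadic, and the sum is over dyadic $r$. It suffices to show that each $\overline S$ is rectifiable and has finite measure.

For each dyadic $r\le r_1$, choose a maximal $r/4$-separated set $X_r\subset S$, and put
\[
\epsilon(y,r):=\sum_{z\in X_r\cap B_r(y)}r^{-2}\dist(y,L_{z,r})^2 .
\]
This function is lower semicontinuous in $y$. So \eqref{plane} implies $\sum_r\epsilon(y,r)\le C\eta$ on all of $\overline S$.

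Let $\mathfrak m$ be a measure on $\overline S$. If $z\in\overline S$ and $r/4\le t\le r/2$, then $B_t(z)\subset B_r(z')$ for some $z'\in X_r$. Hence
\[
\beta_{\mathfrak m}(z,t)^2\le Cr^{-k}\int_{B_{r/2}(z)}\epsilon(y,r)\,d\mathfrak m(y).
\]
Suppose that $0\le\rho<s\le r_1/4$, and that $\mathfrak m(B_t(y))\le\Theta t^k$ for all $y$ and all $\rho\le t\le3s$. Fubini's theorem then gives
\begin{equation}\label{carleson}
\int_{B_s(x)}\int_\rho^s\beta_{\mathfrak m}(z,t)^2\,\frac{dt}t\,d\mathfrak m(z)\le C\Theta\eta\,\mathfrak m(B_{3s}(x))\le C\Theta^2\eta s^k .
\end{equation}

First take $\mathfrak m=(\rho/2)^k\sum_{x\in X}\delta_x$, where $X\subset\overline S$ is $\rho$-separated. Note that $\beta_{\mathfrak m}(z,t)=0$ for $z\in X$ and $t\le\rho$. We claim that
\[
\mathfrak m(B_s(x))\le\Theta_0s^k\qquad\text{for all }x\text{ and all }s=2^i\rho\le r_1/16,\ i\ge0,
\]
where $\Theta_0\ge C_d$ is a dimensional constant for which this holds when $i=0$. Assume the claim up to the radius $s$. A covering argument gives $\mathfrak m(B_t(y))\le C\Theta_0t^k$ for $\rho\le t\le12s$. If $\eta$ is small, \eqref{carleson} verifies the hypothesis of Theorem \ref{NV} in $B_{4s}(x)$, after rescaling. That theorem gives the claim for the radius $2s$.

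Letting $\rho\downarrow0$, we conclude that $\mathcal H^k(\overline S\cap B_s(x))\le Cs^k$ for all small $s$. In particular $\mathcal H^k(\overline S)<\infty$. We may now apply \eqref{carleson} with $\mathfrak m=\mathcal H^k|_{\overline S}$ and $\rho=0$. By Theorem \ref{AT}, $\overline S$ is rectifiable.
\end{proof}

\appendix
\section{Proof of Proposition \ref{kernel}}\label{app}

The frozen problem is invariant under dilations and under rotations about the normal. We let these act with complex parameters, and switch them on so slowly that the energy stays coercive. This is where isotropy is used.

\subsection{The rescaled problem} Use boundary normal coordinates $(x',x_n)$, and write vector fields in the coordinate frame, so that $v\cdot\nu=v_n$. Replace $x$ by $(y,0)+\rho x$. After multiplication by $\rho^{2-n}$, the elastic energy becomes a bilinear form $\mathcal E(v,\phi)$, whose integrand involves $v,\phi$ and their first derivatives. As $(y,\rho)\to0$, its coefficients converge, uniformly on every ball of $\C^n$, to those of
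\[
\mathcal E_0(v,\phi)=\int\lambda(0)\tr\nabla v\,\tr\nabla\phi+\mu(0)\tr\big((\nabla v+\nabla v^T)\nabla\phi\big).
\]

Let $S$ be a large number, to be chosen, and let $A=\{e^{-S}<|x|<e^S,\ x_n>0\}$. Let $X$ be the space of $\phi\in H^1(A;\C^n)$ which vanish on the spherical parts of $\partial A$ and satisfy $\phi_n=0$ on the flat part. Extend $\phi'$ evenly and $\phi_n$ oddly in $x_n$, and integrate by parts. Since $\lambda+\mu>0$, we obtain
\begin{equation}\label{korn}
\mathcal E_0(\phi,\bar\phi)\ge\mu(0)\|\nabla\phi\|_{L^2(A)}^2,\qquad\phi\in X .
\end{equation}

For small $y$ and $\rho$, the field $v(x)=\rho^dP_y((y,0)+\rho x)$ has $v_n=0$ on the flat part of $\partial A$, and satisfies $\mathcal E(v,\phi)=0$ for all $\phi\in X$. By \eqref{poisson}, $\|v\|_{H^1(A)}\le C_S$.

\subsection{The deformation} Let $Q$ be the antisymmetric matrix with $Q\xi=\eta$, $Q\eta=-\xi$ and $Q=0$ on $\{\xi,\eta\}^\perp\subset\R^n$. If $n=2$, let $Q=0$. Fix $\theta_0\in C_c^\infty(-1,1)$ with $0\le\theta_0\le1$ and $\theta_0=1$ on $[-\frac12,\frac12]$, and put $\theta(x)=\theta_0(S^{-1}\log|x|)$. For $(a,b)\in\C^2$ with $|a|,|b|<3L$, define
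\[
\ell=e^{\theta a},\qquad\mathcal R=e^{\theta bQ},\qquad\Phi(x)=\ell(x)\mathcal R(x)x .
\]
The matrix $\mathcal R$ is complex orthogonal and fixes $e_n$. Since $|x||\nabla\theta|\le C/S$,
\[
\nabla\Phi=\ell\,\mathcal R\,\big(I+O_L(1/S)\big).
\]

For real $(a,b)$ and large $S$, the map $\Phi$ is a diffeomorphism of $A$. It preserves the flat part of $\partial A$ and is the identity near the spherical parts. Substitute
\[
v\circ\Phi=\mathcal R\tilde v,\qquad\phi\circ\Phi=\ell^{2-n}\mathcal R\tilde\phi .
\]
Then $\phi\mapsto\tilde\phi$ is a bijection of $X$, we have $\tilde v\in v+X$, and $\mathcal E(v,\phi)=\mathcal E^{a,b}(\tilde v,\tilde\phi)$ for a new form $\mathcal E^{a,b}$. When $y$ and $\rho$ are small, the coefficients of $\mathcal E^{a,b}$ are holomorphic on the whole polydisc $|a|,|b|<3L$.

We compare $\mathcal E^{a,b}$ with $\mathcal E_0$. The chain rule gives
\[
(\nabla v)\circ\Phi=\ell^{-1}\mathcal R(\nabla\tilde v+e_1)\mathcal R^{-1},\qquad(\nabla\phi)\circ\Phi=\ell^{1-n}\mathcal R(\nabla\tilde\phi+e_2)\mathcal R^{-1},
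\]
and $\det\nabla\Phi=\ell^n(1+O_L(1/S))$. Here $|e_1|\le C_LS^{-1}(|\nabla\tilde v|+|\tilde v|/|x|)$, and $e_2$ obeys the same bound in terms of $\tilde\phi$. The powers of $\ell$ cancel. The integrand of $\mathcal E_0$ is invariant under conjugation by complex orthogonal matrices, so $\mathcal R$ cancels too.

If $n\ge3$, Hardy's inequality gives $\|\tilde\phi/|x|\|_{L^2}\le C_n\|\nabla\tilde\phi\|_{L^2}$ on $X$. If $n=2$, the undifferentiated terms in $e_1,e_2$ are absent, because $\mathcal R=I$ and $\ell^{2-n}=1$. In both cases
\[
|\mathcal E^{a,b}(\phi,\phi')-\mathcal E_0(\phi,\phi')|\le\big(C_LS^{-1}+o(1)\big)\|\nabla\phi\|_{L^2}\|\nabla\phi'\|_{L^2},\qquad\phi,\phi'\in X,
\]
where $o(1)\to0$ as $(y,\rho)\to0$ with $S$ fixed. Fix $S$ large, and then take $y$ and $\rho$ small. By \eqref{korn}, the forms $\mathcal E^{a,b}$ are uniformly coercive on $X$.

\subsection{The continuation} By the Lax--Milgram theorem there is a unique $v^{a,b}\in v+X$ with $\mathcal E^{a,b}(v^{a,b},\phi)=0$ for all $\phi\in X$. It is holomorphic in $(a,b)$ and bounded in $H^1(A)$. For real $(a,b)$, uniqueness gives $v^{a,b}=\mathcal R^{-1}v\circ\Phi$.

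The forms are coercive and have uniformly smooth coefficients. Boundary regularity therefore bounds $v^{a,b}$ in $C^2$ near the point $(\xi,0)$. In particular, $v^{a,b}(\xi,0)$ and $\nabla v^{a,b}(\xi,0)$ are bounded holomorphic functions of $(a,b)$.

We have $\theta=1$ near $(\xi,0)$, and the pressure is a first order operator with analytic coefficients. So for real $(a,b)$ the quantity
\[
F(a,b):=\rho^{d+1}K\big(y+\rho e^a(\xi\cos b+\eta\sin b),\,y\big)
\]
is a linear combination of the entries of $v^{a,b}(\xi,0)$ and $\nabla v^{a,b}(\xi,0)$, with bounded holomorphic coefficients. Thus $F$ extends holomorphically to $|a|,|b|<3L$, with a bound independent of $y,\rho,\xi,\eta$.

By \eqref{realK}, $e^{(d+1)a}F(a,b)\to-c_*$ at real points as $(y,\rho)\to0$, uniformly in $\xi,\eta$. By Montel's theorem and the identity theorem, the convergence is uniform on $|a|,|b|\le2L$. The same two theorems show that the extension is continuous in $y,\xi,\eta$.

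Finally, $\mathcal K(a+\log\rho,b)=e^{(d+1)a}F(a,b)$ at real points. The extensions obtained for different $\rho$ agree on their overlaps, which are convex and contain open sets of real points. Together they cover the region in Proposition \ref{kernel}. \qed

\end{document}
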